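\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\g}{\mathfrak g}
\newcommand{\LL}{\mathfrak L}
\newcommand{\HH}{\mathfrak H}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\begin{document}

\title{On change of weight for automorphic forms modulo prime powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study congruences between automorphic forms of different weights on a reductive group that is compact at infinity and quasi-split at $p$. Modulo $p^m$, a locally analytic form is shown to be congruent to a classical form of any weight that has the right central character and lies at distance at least $Cm^3p^m$ from the walls of the Weyl chamber. The level of the classical form at $p$ can be prescribed. If the infinitesimal characters agree modulo $p^m$, distance $Cm$ is enough. The results also apply to modular curves, where the theta operator shows that the factor $p^m$ cannot be improved.

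As an application, let $p\nmid 2n$. Then an $n$-dimensional representation of the Galois group of a $p$-adic field over an Artinian ring is a point of the crystalline deformation ring for all but finitely many regular Hodge--Tate types with a given compatible determinant.
\end{abstract}

\maketitle

\section{Introduction}
Fix a prime $p$; the values $2$ and $3$ are allowed. Write $\OO$ for the ring of integers of $\C_p$ and normalize $|p|=p^{-1}$. Congruences modulo $p^m$ are taken modulo $p^m\OO$.

Let $G$ be a connected reductive group over $\Q_p$, not a torus. Let $Z$ be its centre and $\g$ the Lie algebra of its derived group. Fix a compact open subgroup $K\subset G(\Q_p)$ and put $Z_K:=K\cap Z(\Q_p)$. By a weight we mean a dominant weight $\mu$ of $G_{\C_p}$, and $V_\mu$ is the irreducible representation with highest weight $\mu$. We measure the size of $\mu$ by
$$
\Lambda(\mu):=\min_\alpha\,\langle\mu,\alpha^\vee\rangle,\qquad
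\Lambda^+(\mu):=\min_H\,\max_{\alpha\text{ in }H}\,\langle\mu,\alpha^\vee\rangle .
$$
Here $\alpha$ runs over the simple roots of $G_{\C_p}$, and $H$ over the $\Q_p$-simple factors of $G/Z$.

Choose a $K$-stable lattice in a faithful representation of $G$, and let $\LL\subset\g$ consist of the elements preserving it. For large $n$, the set $K_n:=\exp(p^n\LL)$ is a normal subgroup of $K$. It is contained in the group $\KK_n:=\exp(p^n\LL\otimes\OO)\subset G(\C_p)$, which we regard as a closed polydisc.

Choose also a Chevalley lattice $\g^\circ\subset\g\otimes\C_p$ for the simply connected group. Fix generators $D_i$ of the centre of $U(\g\otimes\C_p)$ that lie in $U(\g^\circ)$ and whose symbols are basic invariants. The scalar $\chi_\mu(D_i)$ by which $D_i$ acts on $V_\mu$ is a polynomial over $\OO$ in the numbers $\langle\mu,\alpha^\vee\rangle$.

Let $\CC(K)$ be the space of continuous functions $K\to\C_p$, with the supremum norm and the action of $K$ by right translation. By a \emph{space of $p$-adic automorphic forms} we mean a Banach representation $\Pi$ of $K$ that is the image of a $K$-equivariant projector of norm at most $1$ on a completed direct sum of copies of $\CC(K)$.

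The basic example is the space of continuous functions on $\mathbf G(\Q)\backslash\mathbf G(\mathbb A_f)/K^p$. Here $\mathbf G$ is a reductive group over $\Q$ with $\mathbf G(\mathbb R)$ compact and $\mathbf G_{\Q_p}=G$, and the tame level $K^p$ is neat. Other examples are the completed cohomology of modular curves localized at a non-Eisenstein maximal ideal \cite[\S5.3]{emerton}, and the duals of the patched modules of \cite{ceggps}.

Let $\Pi^\circ$ be the unit ball of $\Pi$, and $\Pi_\mu$ the sum of the $K$-subrepresentations isomorphic to $V_\mu$. In the global examples $\Pi_\mu$ is made up of the classical forms of weight $\mu$ and level $K^pK$, and the norm on $\Pi$ plays the role of the $q$-expansion. A vector $w\in\Pi$ is \emph{$c$-analytic} if its orbit map on $K_c$ extends to a rigid analytic map $\KK_c\to\Pi$. We write $\|w\|_c$ for the supremum norm of this map. A classical form of any weight that is algebraic under $K_c$ is $c$-analytic.

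Our subject is the following question: in which weights does a given form occur modulo $p^m$, if the level is kept fixed?

For elliptic modular forms this question was taken up by Chen, Kiming and Wiese \cite{ckw}. They showed that powers of $p$ can be removed from the level if one admits sums of forms of different weights. Chen and Kiming \cite{ck} proved that the operator $\theta=q\,d/dq$, which twists Galois representations by the cyclotomic character, raises the weight modulo $p^m$ by at most $2+2p^{m-1}(p-1)$, and that this bound can be attained. Iterates of $\theta$ modulo $p^2$ are studied in \cite{arr}. Kiming, Rustom and Wiese \cite{krw}, following an idea of Calegari, proved that all eigenforms of a given level occur weakly modulo $p^m$ in bounded weight. They asked whether the bound can be made independent of the level.

For general groups, the case $m=1$ goes back to Ash and Stevens \cite{as}. For $m>1$ it is well known that the weight can be changed freely if the level at $p$ may grow, and that the sum of all the $\Pi_\mu$ is dense in $\Pi$; see for instance \cite{emerton,fs}. We prove that a single weight suffices, that this weight can be prescribed, and that it need not be much larger than $p^m$.

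\begin{thm}\label{main}
For each $c$ there is a constant $C$, depending only on $c$ and on the data attached above to $G$ and $K$, with the following property. Let $\Pi$ be a space of $p$-adic automorphic forms. Let $w\in\Pi$ be $c$-analytic with $\|w\|_c\le1$, and suppose that $Z_K$ acts on $w$ by a character $\omega$. Let $m\ge1$, and let $\mu$ be a weight with $\mu\equiv\omega\pmod{p^m}$ on $Z_K$. Then
$$
w\in\Pi_\mu+p^m\Pi^\circ
$$
in each of the following cases.
\smallskip

\noindent (i) The group $G$ is quasi-split and $\Lambda(\mu)\ge Cm^3p^m$.
\smallskip

\noindent (ii) The group $G$ is quasi-split, $w$ has an infinitesimal character $\chi$, and for some integer $0\le d\le m$ we have
$$
\chi(D_i)\equiv\chi_\mu(D_i)\pmod{p^{m-d}}\ \text{ for all }i,\qquad \Lambda(\mu)\ge Cm(d+1)^2p^d .
$$

\noindent (iii) The group $G$ is arbitrary and $\Lambda^+(\mu)\ge p^{Cm}$.
\end{thm}

If $K$ is hyperspecial then $G$ is quasi-split, so (i) and (ii) always apply at level prime to $p$. By (ii), the cost of a change of weight is controlled by the distance between the infinitesimal characters. Where Galois representations are available, these characters correspond to Hodge--Tate--Sen weights \cite{dps}. Part (iii) has a weaker bound, but it allows weights close to the walls. If $G$ is adjoint and $\Q_p$-simple, it shows that each element of $\Pi^\circ$ occurs modulo $p^m$ in all but finitely many weights.

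The proof uses neither $q$-expansions nor Shimura varieties. We restrict sections of a line bundle on the flag variety to the $K$-orbit of a point defined over a quadratic extension of $\Q_p$. Sections of degree about $p^{2n}$ separate the balls of radius $p^{-n}$ in this orbit. The stabilizer of the point is a torus, and an argument of Stone--von Neumann type allows us to separate the cosets of $Z_KK_n$ in spite of it. On one such coset the only remaining obstruction comes from the operators $D_i$. They have order at least $2$, so the obstruction is divisible by about $p^{2n}$. The two exponents match, and this gives the factor $p^m$.

Now let $\T$ be a commutative ring of $K$-equivariant operators of norm at most $1$ on $\Pi$, such as the Hecke algebra away from $p$ and the tame level. Let $\T_\mu$ be its quotient acting faithfully on $\Pi_\mu$. We say that a homomorphism $x:\T\to\OO$ \emph{occurs in weight $\mu$ modulo $p^m$} if its reduction modulo $p^m$ factors through $\T_\mu$. This is the analogue of the notion of a weak eigenform in \cite{ckw}. If there is a Galois representation with coefficients in $\T_\mu$, it then specializes to the one attached to $x$ modulo $p^m$.

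\begin{cor}\label{hecke}
Let $x$ be the eigensystem of a nonzero $c$-analytic eigenvector $w$ with central character $\omega\equiv\mu\pmod{p^m}$. In each case of Theorem \ref{main}, $x$ occurs in weight $\mu$ modulo $p^m$.

In particular, if $G$ is quasi-split, there is a constant $C$ independent of $\Pi$ such that every eigensystem of every $\Pi_\lambda$ occurs modulo $p^m$ in a weight $\mu$ with $\langle\mu,\alpha^\vee\rangle\le Cp^m$ for all simple roots $\alpha$. If $G$ is also adjoint, all these eigensystems occur together in any one weight with $\Lambda(\mu)\ge Cm^3p^m$.
\end{cor}

\begin{proof}
The translates of $w$ by $\KK_c$ are $c$-analytic eigenvectors with the same characters and the same norm $\|\cdot\|_c$. By the maximum principle we may therefore assume $\|w\|=\|w\|_c=1$. If $t\in\T$ kills $\Pi_\mu$, Theorem \ref{main} gives $x(t)w\in p^m\Pi^\circ$. Hence $x(t)\equiv0\pmod{p^m}$.

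For the second statement, choose $\mu$ with $\mu-\lambda$ in $p^m$ times the root lattice and apply (ii) with $d=0$. The third statement follows from (i).
\end{proof}

The bound does not depend on the tame level. For non-Eisenstein eigensystems and Hecke operators at the good primes, this answers the question of \cite{krw} recalled above.

Take $G=\GL_2$, and label the weights so that $\theta^jf$ has weight $(k-2+j,j)$ when $f$ has weight $k$. Then Corollary \ref{hecke} recovers the bound for the cyclotomic twist in \cite[Corollary 1]{ck} up to a factor $O(m^3)$. In the other direction, the expansion of $E_2$ found in \cite{ck} shows that our exponent is the correct one.

\begin{thm}\label{sharp}
Let $p\ge5$, and let $f$ be a normalized cuspidal eigenform of level $1$ and weight $k$. Let $m\ge1$, put $d:=m-v_p(k)$, and suppose that $k+2\le p^{d-5}$. Then no $g\in M_{k+2}(\SL_2(\Z),\C_p)$ satisfies
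$$
a_n(g)\equiv n\,a_n(f)\pmod{p^m}\qquad\text{for all $n$ prime to $p$.}
$$
\end{thm}

The form $g$ is not required to be integral. So, by the duality between forms and Hecke operators, the eigensystem of $\theta f$ away from $p$ does not occur in weight $(k,0)$ modulo $p^m$. Yet $(k-1,1)$ and $(k,0)$ have the same central character, and their Casimir eigenvalues differ by $4k$.

For example, let $p=11$. Choose $k\equiv12\pmod{10}$ prime to $p$ with $p^{m-6}\le k\le p^{m-5}-2$, and choose $f$ residually congruent to $\Delta$, so that $f$ is non-Eisenstein. We see that the threshold in (i) must be at least $p^{m-6}$. Thus (i) is optimal for $\GL_2$ up to the factor $m^3$.

Applied to a patched module, Theorem \ref{main} has a purely local consequence. Let $F/\Q_p$ be finite, and let $L/\Q_p$ be a sufficiently large finite extension with residue field $k_L$. Let $\bar r:G_F\to\GL_n(k_L)$ be continuous, and let $\epsilon:G_F\to\OO_L^\times$ be a crystalline character lifting $\det\bar r$. Denote by $R^\epsilon$ the universal lifting ring of $\bar r$ with determinant $\epsilon$. For a regular Hodge--Tate type $\mathbf v$ whose determinant is the type of $\epsilon$, denote by $R^\epsilon_{\mathbf v}$ its reduced, $p$-torsion free crystalline quotient of type $\mathbf v$.

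\begin{cor}\label{cris}
Suppose that $n\ge2$ and $p\nmid2n$. Let $r:G_F\to\GL_n(A)$ be a lifting of $\bar r$ with determinant $\epsilon$ to an Artinian local $\OO_L$-algebra $A$ with residue field $k_L$. Then the corresponding map $R^\epsilon\to A$ factors through $R^\epsilon_{\mathbf v}$ for all but finitely many $\mathbf v$.
\end{cor}

For $n=2$, $F=\Q_p$ and coefficients of characteristic $p$, a convergence statement of this kind was proved by Bao \cite{bao}, under some conditions on $p$ and $\bar r$, by patching coherent cohomology.

The closest precursor of Theorem \ref{main} that we know of is the theorem of Ardakov and Wadsley \cite{aw} that Verma modules are faithful over Iwasawa algebras; see also \cite{mann}. Theorem \ref{main} can be viewed as a quantitative counterpart for finite-dimensional modules. We do not use their result, but Lemma \ref{division} below is a version with estimates of their description of the annihilator of an affinoid Verma module, which goes back to Duflo.

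Our results concern weak eigenforms. We do not prove that the congruent form can be chosen to be an eigenform in characteristic zero, and the finiteness conjecture of \cite{krw} for strong eigenforms is not addressed. We prove optimality only for $\GL_2$, and we do not know whether the factor $m^3$ is needed.

\section{Change of weight modulo prime powers}

From now on $C$ denotes a positive integer that may change from line to line. It may depend on $c$ and on fixed auxiliary choices, but not on $\mu$, $m$, $n$, $M$ or $N$. Since $\|w\|_c$ does not increase with $c$, we may enlarge $c$ when convenient. We assume $c\ge2$ and $Z_K\cap K_c=1$.

\subsection{Matrix coefficients}
Let $A_\mu\subset\CC(K)$ be the span of the functions $g\mapsto\langle v^*,gv\rangle$ with $v\in V_\mu$ and $v^*\in V_\mu^*$. Put
$$
\delta(f):=\inf_{F\in A_\mu}\|f-F\| .
$$
This ultrametric seminorm is invariant under left and right translation by $K$. The space $A_\mu$ is finite-dimensional and defined over a finite extension of $\Q_p$, so it has an orthonormal basis that extends to one of $\CC(K)$. Hence the infimum is attained. It also equals the supremum of $|t(f)|$ over the linear forms $t$ of norm at most $1$ that kill $A_\mu$.

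We write $f^y(g):=f(gy)$. For $f\in A_\mu$ this makes sense for all $y\in G(\C_p)$, and $f^y\in A_\mu$.

We need a supply of elements of $A_\mu$ that are bounded independently of $\mu$. Fix a weight $\nu$ trivial on $Z$, and let $X_\nu\subset\mathbb P(V_\nu)$ be the orbit of the highest weight line. Fix an extension $E/\Q_p$ of finite degree $h$ over which $V_\nu$ is defined, a point $b\in X_\nu(E)$, and a Borel subgroup $B_b\subset G_{\C_p}$ fixing $b$. Let $S_K$ be the stabilizer of $b$ in $K$.

Choose a $K$-stable $\OO_E$-lattice in $V_\nu$ and a primitive vector $v$ on the line $b$. Choose coordinates $\ell_0,\dots,\ell_s$ on the lattice with $v=(1,0,\dots,0)$, and put
$$
z_j(g):=\ell_j(gv)/\ell_0(gv),\qquad z:=(z_1,\dots,z_s).
$$

Fix a finite set of generators $\kappa$ of the monoid of weights. For each of them choose a matrix coefficient $\varphi_\kappa$ of a $B_b$-highest weight vector of $V_\kappa$, with $\varphi_\kappa(1)=\|\varphi_\kappa\|=1$. This is possible because $V_\kappa$ has a $K$-stable lattice. Enlarge $c$ so that $p^c\LL$ acts on all the chosen lattices by multiples of $p^2$.

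If $D\ge0$ and $\mu-D\nu=\sum n_\kappa\kappa$ with all $n_\kappa\ge0$, define
$$
\varphi(g):=\ell_0(gv)^D\prod_\kappa\varphi_\kappa(g)^{n_\kappa},\qquad F_a:=\varphi z^a\quad(a\in\Z_{\ge0}^s,\ |a|\le D).
$$
Each $F_a$ is a product of matrix coefficients of $B_b$-highest weight vectors whose weights add up to $\mu$. Therefore $F_a\in A_\mu$. We have $|F_a|\le1$ on $K\KK_c$ and $|\varphi|=1$ on $\KK_c$.

\begin{prop}\label{orbit}
Let $M\ge c$ and $N\ge1$, and suppose $D\ge CNp^{hM}$. Then $\delta(\vartheta F_a)\le p^{-N}$ for every function $\vartheta:K/S_KK_M\to\OO$ and all $|a|\le N$.
\end{prop}

When $G$ is quasi-split we can make the following \emph{quadratic choice}. Let $\nu$ be the sum of the positive roots, so that $X_\nu$ is the flag variety and $V_\nu$ is defined over $\Q_p$. Let $E$ be a quadratic extension of $\Q_p$. The flag variety contains an affine space over $\Q_p$ as an open subset. So the pairs $(b,\bar b)$ of conjugate $E$-points are Zariski dense in $X_\nu\times X_\nu$, and we may take $b$ opposite to $\bar b$.

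Then $S:=B_b\cap B_{\bar b}$ is a maximal torus over $\Q_p$, and $S_K=K\cap S(\Q_p)$. Finally we take $D:=\lfloor\Lambda(\mu)/2\rfloor$. Let $\mathbf 1_n$ be the characteristic function of $Z_KK_n$.

\begin{prop}\label{local}
Make the quadratic choice. If $n\ge C$, $N\ge1$ and $\Lambda(\mu)\ge Cn^2Np^{2n}$, then
$$
\delta(\mathbf 1_nF_a^y)\le p^{-N}\qquad\text{for all }|a|\le N\text{ and }y\in\KK_{c+1}.
$$
\end{prop}

The proofs rest on four lemmas. The first is a form of Amice's interpolation theorem \cite{amice}.

\begin{lem}\label{interp}
(a) Let $P$ be a polynomial of total degree at most $j$, with coefficients in an ultrametric seminormed space over $\C_p$. If its values at $\Z_p$-points have seminorm at most $\varepsilon$, then its coefficients have seminorm at most $p^j\varepsilon$.

(b) Let $[E:\Q_p]=h$. Every function $(\OO_E/p^M)^s\to\OO$ is congruent modulo $p^N$ on $\OO_E^s$ to a polynomial over $\C_p$ of degree at most $j:=2shNp^{hM}$, with coefficients bounded by $p^j$.
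\end{lem}

\begin{proof}
For (a), expand $P$ in products of binomial coefficients and use $v_p(i!)\le i$.

For (b), let $R$ be a set of representatives of $\OO_E/p^M$. For $r\in R$ put
$$
L_r(x):=\prod_{r'\ne r}\frac{x-r'}{r-r'} .
$$
If $x\equiv r\pmod{p^M}$, then $|L_r(x)-1|<1$. If $x\equiv r''\ne r$, then $|L_r(x)|=|x-r''|/|r-r''|<1$, because $\prod_{r'\ne r}|r-r'|$ does not depend on $r$.

Put $e:=hN$. The polynomial
$$
Q(X):=\sum_{i\ge e}\binom{2e-1}{i}X^i(1-X)^{2e-1-i}
$$
is $0$ modulo $X^e$ and $1$ modulo $(1-X)^e$. So $Q(L_r)$ is congruent modulo $p^N$ to the characteristic function of $r+p^M\OO_E$. Take products over the $s$ variables and then linear combinations. The bound on the coefficients follows from (a).
\end{proof}

\begin{lem}\label{spread}
Let $\Phi:\KK_c\to\CC(K)$ be rigid analytic and bounded by $1$, and let $j\ge3$. If $\delta(\Phi(y))\le p^{-2jN}$ for $y\in K_{c+j}$, then $\delta(\Phi(y))\le p^{-N}$ for $y\in\KK_{c+1}$.
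\end{lem}

\begin{proof}
Write $\Phi=\sum\Phi_\beta x^\beta$ in the coordinates given by a basis of $p^c\LL$. Then $\|\Phi_\beta\|\le1$. On $K_{c+j}$ the terms with $|\beta|>2N$ are bounded by $p^{-2jN}$. Lemma \ref{interp}(a), applied to the remaining terms, gives
$$
\delta(\Phi_\beta)\le p^{j|\beta|+2N-2jN}\le p^{-N}\qquad\text{for }|\beta|\le N .
$$
The terms with $|\beta|>N$ are bounded by $p^{-N}$ on $\KK_{c+1}$.
\end{proof}

\begin{lem}\label{generic}
Suppose that $\nu$ is nontrivial on each $\Q_p$-simple factor of $G/Z$. Then the points of $X_\nu(\overline\Q_p)$ whose stabilizer in $K$ is $Z_K$ are dense in $X_\nu(\C_p)$.
\end{lem}

\begin{proof}
The $\Q_p$-points of a $\Q_p$-simple adjoint group inject into each of its absolutely simple factors. So an element of $K$ that acts trivially on $X_\nu$ is central. Hence a point $b_0\in X_\nu(\C_p)$ that is generic over $\overline\Q_p$ has stabilizer $Z_K$. Such points are dense, and it suffices to show that all points near $b_0$ have the same stabilizer.

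The derivative $\g\to T_{b_0}X_\nu$ of the orbit map is injective. Its norm is therefore bounded below on the compact set $\LL\setminus p\LL$, and the same bound holds at all points near $b_0$. By Taylor's formula there is a $j$ such that no nontrivial element of $K_j$ fixes any of these points. The set $K\setminus Z_KK_j$ is compact. After shrinking the neighbourhood, none of its elements fixes such a point either.
\end{proof}

The next lemma deals with the stabilizer $S_K$. Its proof adapts the usual argument for Heisenberg groups.

\begin{lem}\label{heis}
Make the quadratic choice. There are constants $r>c$ and $e\ge0$ such that the following holds for $n\ge C$ and $M:=n+r+e$. There is a character $\psi$ of $Z_KK_n/Z_KK_M$ whose extension $\Psi$ by zero to $K$ is a finite sum
$$
\Psi=\sum_i\vartheta_i^{y_i},\qquad y_i\in K_r,
$$
where the $\vartheta_i$ are functions on $K/S_KK_M$ with $\|\vartheta_i\|\le p^{Cn}$.
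\end{lem}

\begin{proof}
Let $\mathfrak s:=\g\cap\operatorname{Lie}S$. Choose a linear form $\xi:\g\to\Q_p$ with $\xi(\LL)\subset\Z_p$ that vanishes on $\mathfrak s$ and is nonzero on each root space of $S_{\C_p}$. This is possible because the last condition is Zariski open. The stabilizer of $\xi$ in $S$ is $Z$, and no nonzero $H\in\mathfrak s$ satisfies $\xi([H,\g])=0$. Therefore
$$
\HH:=\{H\in\mathfrak s:\ \xi([H,\LL])\subset\Z_p\}
$$
is a lattice. Every linear form $\HH\to\Z_p$ is of the form $H\mapsto\xi([H,X])$ with $X\in\LL$. Choose $e\ge 0$ with $p^e\HH\subset\LL$. For $j\ge r_0:=c+2e+3$ put $S_j:=\exp(p^j\HH)$, a subgroup of $S_K\cap K_{j-e}$.

If $H\in\HH\setminus p\HH$ and $j\ge r_0$, then
$$
\xi\circ\Ad(\exp p^jH)-\xi\equiv p^j\xi([H,\cdot\,])\not\equiv0\pmod{p^{j+1}}
$$
on $\LL$. The orbit map of $\xi$ is injective on the compact group $S_K/Z_K$. So for large $r\ge r_0$ the stabilizer of $\xi\bmod p^r$ in $S_K$ lies in $Z_KS_{r_0}$. By the displayed congruence it equals $Z_KS_r$. We fix such an $r$.

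Let $\zeta$ be a primitive $p^M$-th root of unity, and put $\psi(\exp Y):=\zeta^{\xi(Y)}$ for $Y\in p^n\LL$. If $2n-1\ge M$, the Campbell--Hausdorff formula shows that $\psi$ is a character of $K_n/K_M$. We extend it trivially to $Z_K$. It is trivial on $S_{M-r}\subset K_n$. Its restriction $\psi'$ to $K_{M-r}$ is determined by, and determines, $\xi\bmod p^r$. So $\psi'$ is fixed by $K_r$, and its stabilizer in $S_K$ is $Z_KS_r$.

Consider the finite group $\Gamma:=S_KK_r/Z_KK_M$, which has order at most $p^{Cn}$. We claim that every irreducible representation $\tau$ of $\Gamma$ containing $\psi$ has a nonzero $S_K$-fixed vector.

Let $W\subset\tau$ be the $\psi'$-eigenspace. It is stable under $K_r$ and $S_r$, and it has a nonzero $S_{M-r}$-fixed vector. Suppose that $r\le j<M-r$ and $W^{S_{j+1}}\ne0$. Choose $0\ne u\in W$ and a linear form $\eta:\HH\to\Z_p$ with
$$
\exp(p^jH)\,u=\zeta^{p^{M-1}\eta(H)}u\qquad(H\in\HH).
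$$
Choose $X\in\LL$ with $\xi([H,X])=-\eta(H)$ for all $H$, and put $y:=\exp(p^{M-1-j}X)\in K_r$. For $\sigma=\exp(p^jH)$ the Campbell--Hausdorff formula gives
$$
\log(\sigma^{-1}y^{-1}\sigma y)\equiv p^{M-1}[H,X]\pmod{p^M\LL},
$$
since the terms of degree at least $3$ lie in $p^{(M-1-e)+(r-e)-2}\LL$. This commutator belongs to $K_{M-r}$, and it acts on $W$ by $\zeta^{-p^{M-1}\eta(H)}$. It follows that $yu\in W$ is fixed by $S_j$.

By descending induction, $W$ has a nonzero $S_r$-fixed vector. Its translates under $S_K/Z_KS_r$ lie in distinct eigenspaces of $K_{M-r}$. Their sum is therefore a nonzero $S_K$-fixed vector, and the claim is proved.

Let $e_S$ be the idempotent of the image of $S_K$ in the group algebra of $\Gamma$. The central element $\sum_{\gamma\in\Gamma}\gamma e_S\gamma^{-1}$ acts on $\tau$ by the integer
$$
n_\tau=|\Gamma|\dim\tau^{S_K}/\dim\tau .
$$
By the claim, $1\le n_\tau\le|\Gamma|$ if $\tau$ contains $\psi$. Only such $\tau$ contribute to the isotypic decomposition $\Psi=\sum\Psi_\tau$ in the right regular representation of $\Gamma$. Hence
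$$
\Psi=\sum_\tau\sum_{\gamma\in\Gamma}n_\tau^{-1}\,\gamma e_S\gamma^{-1}\Psi_\tau .
$$
Each $\gamma e_S\gamma^{-1}$ equals $ye_Sy^{-1}$ for some $y\in K_r$. The function $n_\tau^{-1}e_Sy^{-1}\Psi_\tau$ is right $S_K$-invariant and has norm at most $|\Gamma|^3$. Extending these functions by zero to $K$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{orbit}]
The orbit map $K/S_K\to\mathbb P^s(E)$ is an injective immersion of compact $p$-adic manifolds. So
\begin{equation}\label{lip}
gb\equiv g'b\pmod{p^{M+C}}\quad\Longrightarrow\quad g^{-1}g'\in S_KK_M\qquad(g,g'\in K).
\end{equation}
Let $K'\subset K$ be the set where $|\ell_0(gv)|=1$. By \eqref{lip}, the restriction of $\vartheta$ to $K'$ is a function of $z\in(\OO_E/p^{M+C})^s$. By Lemma \ref{interp}(b) it is congruent modulo $p^N$ to $P(z)$, where $P$ has degree at most $j=CNp^{hM}$ and coefficients bounded by $p^j$.

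If $D\ge N+j$, then $F_aP(z)$ is a linear combination of the $F_{a'}$ and lies in $A_\mu$. On $K'$ it is congruent to $\vartheta F_a$ modulo $p^N$. Outside $K'$ we have $|\ell_0(gv)|\le p^{-1/h}$, so both functions are bounded there by $p^{j-(D-N-j)/h}$. This is at most $p^{-N}$ once $D\ge(h+1)(N+j)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
Take $r$, $M$, $\psi$ and $\Psi$ from Lemma \ref{heis}. Let $N'$ be a sufficiently large constant multiple of $nN$. Since $h=2$ and $M-n$ is constant, the hypothesis on $\Lambda(\mu)$ allows us to apply Proposition \ref{orbit} with $2MN'$ in place of $N$.

Let $\vartheta:K/S_KK_M\to\OO$ and $|a|\le N'$. For $y\in K_M$ we have $\vartheta F_a^y=(\vartheta F_a)^y$, and so $\delta(\vartheta F_a^y)\le p^{-2MN'}$. Lemma \ref{spread} then gives $\delta(\vartheta F_a^y)\le p^{-N'}$ for all $y\in\KK_{c+1}$. Now
$$
\Psi F_a^y=\sum_i\bigl(\vartheta_iF_a^{y_i^{-1}y}\bigr)^{y_i},
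$$
and therefore
\begin{equation}\label{twisted}
\delta(\Psi F_a^y)\le p^{Cn-N'}\qquad(|a|\le N',\ y\in\KK_{c+1}).
\end{equation}

It remains to remove the character $\psi$. The set $\KK_{c+1}b$ is open in $X_\nu(\C_p)$. By Lemma \ref{generic} we can fix $y_0\in\KK_{c+1}$ such that $y_0b$ has stabilizer $Z_K$ and is defined over a finite extension $E'$ of $E$. Let $y\in K_{c+3}y_0$. For $g\in Z_KK_n$ put
$$
\tilde z(g):=p^{c-n}\bigl(z(gy)-z(y)\bigr)\in\OO_{E'}^s .
$$
By \eqref{lip} for the point $y_0b$, the value $\psi(g)$ depends only on $\tilde z(g)$ modulo $p^{M+C-n}$. This modulus is independent of $n$. So Lemma \ref{interp}(b) gives a polynomial $Q$ of degree at most $CN$, with coefficients bounded by $p^{CN}$, such that
$$
\psi\cdot Q(\tilde z)\equiv1\pmod{p^{6N}}\qquad\text{on }Z_KK_n .
$$

For $|a|\le N$, the function $F_a^yQ(\tilde z)$ is a linear combination of the $F_{a'}^y$ with $|a'|\le CN$, with coefficients bounded by $p^{CnN}$. By \eqref{twisted} and the choice of $N'$ we get $\delta(\mathbf 1_nF_a^y)\le p^{-6N}$ for $y\in K_{c+3}y_0$. Finally, apply Lemma \ref{spread} with $j=3$ to the map $y_1\mapsto\mathbf 1_nF_a^{y_1y_0}$.
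\end{proof}

\subsection{Infinitesimal characters and the weight bounds}
The algebra $U(\g\otimes\C_p)$ acts on analytic functions by differentiating right translation. Let $U^\circ_{\le j}$ be the part of $U(\g^\circ)$ of degree at most $j$, and put
$$
U_\ell:=\sum_{j\ge0}p^{\ell j}U^\circ_{\le j}.
$$
Choose $c_1\ge0$ with $p^{c_1}\LL\subset\g^\circ$ and $p^{c_1}\g^\circ\subset p^c\LL\otimes\OO$. Then
\begin{equation}\label{deriv}
\|uf\|_c\le p^{c_1j}\|f\|_c\qquad(u\in U^\circ_{\le j}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
View $w$ as an element of a completed direct sum of copies of $\CC(K)$. Its coordinates satisfy the hypotheses imposed on $w$, and all but finitely many have norm at most $p^{-m}$. The projector onto $\Pi$ maps each copy of $A_\mu$ into $\Pi_\mu$. So we may assume that $w$ is a function $f\in\CC(K)$, and we have to prove $\delta(f)\le p^{-m}$.

The hypotheses on $f$ are preserved by left translation. Hence it suffices to prove $\delta(\mathbf 1_nf)\le p^{-m}$ for all such $f$, with one value of $n$.
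\smallskip

\noindent\emph{(i) and (ii)} Make the quadratic choice, and put $d:=m$ in case (i). In both cases
\begin{equation}\label{defect}
\|(D_i-\chi_\mu(D_i))f\|_c\le p^{C+d-m}.
\end{equation}
Let $C_0$ be the constant of Lemma \ref{division} below, and put $N:=(C_0+c_1+1)m$. Take $n:=\lceil d/2\rceil+n_0$ with a sufficiently large constant $n_0$, and put $\ell:=n-c_1-1$. The hypothesis on $\Lambda(\mu)$ ensures that Proposition \ref{local} applies to $n$ and $N$.

Let $t$ be a linear form of norm at most $1$ that kills $A_\mu$. For a function $\phi$ on $K_n$, let $\tilde\phi$ be its extension to $Z_KK_n$ with central character $\mu$, extended by zero to $K$. Put $t_0(\phi):=t(\tilde\phi)$. This is a measure on $K_n$ of norm at most $1$. By the hypothesis on $\omega$ and by Proposition \ref{local},
$$
t(\mathbf 1_nf)\equiv t_0(f)\pmod{p^m},\qquad |t_0(F_a^y)|\le p^{-N}\quad(|a|\le N,\ y\in\KK_{c+1}).
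$$

Integrate $(\log k)^j/j!$ against $t_0$. The result is an element $u^{[j]}$ of $p^{\ell j}U^\circ_{\le j}$, and Taylor's formula gives $t_0(\phi)=\sum_j(u^{[j]}\phi)(1)$ for $c$-analytic $\phi$. Put $u:=\sum_{j\le m}u^{[j]}\in U_\ell$. If $n_0$ is large, then $(\ell-c_1)m\ge N$, and \eqref{deriv} shows that
$$
|t_0(\phi)-(u\phi)(1)|\le p^{-N}\|\phi\|_c .
$$
In particular $u$ satisfies the hypothesis of Lemma \ref{division} with $J=m$. Therefore
$$
u=\sum_iu_i\,(D_i-\chi_\mu(D_i))+u',\qquad u_i\in p^{2\ell-C_0}U_\ell,\quad u'\in p^{(c_1+1)m}U^\circ_{\le m}.
$$
By \eqref{deriv}, $|(u'f)(1)|\le p^{-m}$. By \eqref{deriv} and \eqref{defect}, the other terms contribute at most $p^{C_0-2\ell+C+d-m}$ to $|(uf)(1)|$. This is at most $p^{-m}$ for large $n_0$. Thus $|t(\mathbf 1_nf)|\le p^{-m}$ for all $t$, as required.
\smallskip

\noindent\emph{(iii)} In each $\Q_p$-simple factor of $G/Z$ pick a simple root $\alpha$ for which $\langle\mu,\alpha^\vee\rangle$ is maximal. There are finitely many possibilities, so we may regard these roots as fixed. Let $\nu$ be a weight trivial on $Z$ that pairs positively with their coroots and trivially with the other simple coroots. Then $\mu-D\nu$ is dominant for $D=\lfloor\Lambda^+(\mu)/C\rfloor$. By Lemma \ref{generic} we can choose $E$ and $b$ with $S_K=Z_K$.

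On $\KK_c$ the function $f/\varphi$ is analytic and bounded by $1$. Also $\omega\equiv\mu\pmod{p^m}$ on $Z_K$. So $\mathbf 1_cf$ is congruent modulo $p^m$ to $\vartheta\varphi$ for some $\vartheta:K/Z_KK_{c+m}\to\OO$. Proposition \ref{orbit} gives $\delta(\mathbf 1_cf)\le p^{-m}$ as soon as $D\ge Cmp^{h(c+m)}$. This holds if $\Lambda^+(\mu)\ge p^{Cm}$.
\end{proof}

\begin{lem}\label{division}
Make the quadratic choice. There is a constant $C_0$ with the following property. Let $\ell\ge C_0$ and $1\le J\le D$, and let $u\in U_\ell$ have degree at most $J$. Suppose that $|(uF_a^y)(1)|\le p^{-N}$ for all $|a|\le J$ and $y\in\KK_{c+1}$. Then
$$
u=\sum_iu_i\,(D_i-\chi_\mu(D_i))+u'
$$
with $u_i\in p^{2\ell-C_0}U_\ell$ and $u'\in p^{N-C_0J}U^\circ_{\le J}$.
\end{lem}

\begin{proof}
Let $\mathcal X$ be the flag scheme over $\OO$ belonging to $\g^\circ$. It is covered by the Weyl group translates $\Omega$ of the big cell. Each $\Omega$ is an affine space, with coordinates $x$.

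Consider the line bundle whose local sections are the functions on $G$ that transform by $\mu$ under right translation by $B_b$. The $F_a$ are global sections of it. Trivialize the corresponding bundles for $\nu$ and the $\kappa$ over $\Omega$. Multiplying these trivializations according to $\mu=D\nu+\sum n_\kappa\kappa$, we get a trivializing section $\varphi_\Omega$.

Differentiating left translation gives an anti-homomorphism
$$
\Theta_\Omega:U(\g^\circ)\longrightarrow\OO[x,\partial].
$$
It sends $\g^\circ$ to first order operators whose coefficients have bounded degree, since the terms of order zero are linear in $\mu$. It kills each $D_i-\chi_\mu(D_i)$. The value at $y$ of the section obtained by applying $u$ to $F_a$ in this way is $(uF_a^y)(1)$.

We first show that all coefficients of $\Theta_\Omega(u)=\sum_{|\beta|\le J}c_\beta(x)\partial^\beta$ are bounded by $p^{CJ-N}$. Fix a small polydisc in $\Omega(\C_p)$ that is contained in $\KK_{c+1}b$ and on which some of the $z_j$ form a system of coordinates. Let $x_0=yb$ be a point of it.

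Normalize $\varphi_\Omega/\varphi$ to take the value $1$ at $x_0$. It is a product of powers of finitely many fixed analytic functions, normalized in the same way. So its Taylor coefficients of order $j$ are bounded by $p^{Cj}$, independently of $\mu$ and $x_0$. Consequently, for $|\beta|\le J$, the section
$$
\frac{\varphi(y)}{\varphi_\Omega(y)}\,\varphi_\Omega\cdot(x-x_0)^\beta
$$
has the same $J$-jet at $x_0$ as a linear combination of the $F_a$ with $|a|\le J$ and coefficients bounded by $p^{CJ}$. Apply $u$ and evaluate at $y$. Since $|\varphi(y)|=1$, we get $|\beta!\,c_\beta(x_0)|\le p^{CJ-N}$. The polynomial $c_\beta$ has degree at most $CJ$, and $x_0$ ranges over a fixed polydisc. The asserted bound on its coefficients follows.

Next we consider symbols. Let $\sigma_i$ be the symbol of $D_i$, of degree $d_i\ge2$. By Kostant \cite{kostant}, the $\sigma_i$ generate the ideal of the nilpotent cone in $(\g\otimes\C_p)^*$. So they cut out a reduced affinoid $\mathcal N$ in the unit ball dual to $\g^\circ$.

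A point of $\mathcal N$ kills some Borel subalgebra. That subalgebra corresponds to an $\OO$-point of $\mathcal X$, hence of some $\Omega$, and $\g^\circ$ surjects onto the tangent space there. So the point of $\mathcal N$ comes from an integral cotangent vector of $\Omega$. For a homogeneous $P\in\operatorname{Sym}(\g\otimes\C_p)$, it follows that $\sup_{\mathcal N}|P|$ is at most the largest Gauss norm of the images of $P$ under the maps $\operatorname{gr}\Theta_\Omega$.

On a reduced affinoid the supremum norm is equivalent to the residue norm \cite[6.2.4]{bgr}. Using also the open mapping theorem, and taking homogeneous parts, we can write
\begin{equation}\label{symbol}
P=\sum_iP_i\sigma_i+P',\qquad |P_i|\le p^{C_1}|P|,\qquad |P'|\le p^{C_1}\sup_{\mathcal N}|P|\le p^{C_1}|P|,
\end{equation}
with $P_i$ and $P'$ homogeneous and with a constant $C_1$.

We now divide, starting from the top degree. Suppose that we have an element $u^{(j)}\in U_\ell$ of degree at most $j$ such that all $\Theta_\Omega(u^{(j)})$ have coefficients bounded by $\varepsilon_j$. Initially $u^{(J)}=u$ and $\varepsilon_J=p^{CJ-N}$. Its symbol $P$ of degree $j$ satisfies $|P|\le p^{-\ell j}$ and $\sup_{\mathcal N}|P|\le\varepsilon_j$. Apply \eqref{symbol}, lift $P_i$ and $P'$ to $\tilde P_i$ and $\tilde P'$ by means of a Poincar\'e--Birkhoff--Witt basis, and put
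$$
u^{(j-1)}:=u^{(j)}-\sum_i\tilde P_i\,(D_i-\chi_\mu(D_i))-\tilde P' .
$$
This has degree at most $j-1$. The subtracted terms lie in $p^{\ell j-C_1}U^\circ_{\le j}$, so $u^{(j-1)}\in U_\ell$ if $\ell\ge C_1$. We may take $\varepsilon_{j-1}=p^{C_1}\varepsilon_j$.

The process ends with $u^{(-1)}=0$. At each step $\tilde P_i\in p^{\ell d_i-C_1}U_\ell$, and the coefficients of $\tilde P'$ are bounded by $p^{C_1(J+1)}\varepsilon_J$. Summing over the steps and using $d_i\ge2$ proves the lemma.
\end{proof}

\subsection{The $\theta$ operator}
In this subsection $p\ge5$. We work over $\OO$ on a geometric component of the modular curve $X(3)$, on which the Hodge bundle has degree $1$. A form modulo $p^m$ on the ordinary locus is determined by its weight and its $q$-expansion \cite{katz}. Its \emph{pole order} is the least $a\ge0$ such that its product with $E_{p-1}^a$ extends over the supersingular points.

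\begin{proof}[Proof of Theorem \ref{sharp}]
Suppose that $g$ exists. Let $f^*$ and $g^*$ be obtained from $f$ and $g$ by deleting the terms of index divisible by $p$. They are forms on $\Gamma_0(p^2)$ with integral $q$-expansions, and $g^*\equiv\theta f^*\pmod{p^m}$. Modulo the maximal ideal they reduce to $\theta^{p-1}f$ and $\theta f$. These are nonzero forms of level $1$ and of weights $k+p^2-1$ and $k+p+1$. So at each supersingular point the reductions of $f^*$ and $g^*$ have order between $-(p+1)$ and $k+p^2$.

We claim that modulo $p^m$ both $f^*$ and $g^*$ have pole order at most
$$
B:=(p^2+p)(k+2)+p+1+2pm .
$$
On a supersingular disc, trivialize the Hodge bundle and use $X=E_{p-1}$ as a parameter. The canonical subgroup of order $p^2$ exists where $v_p(X)\le1/(2p)$; see \cite[\S3]{buzzard}. So each of the two forms has an expansion $\sum_{i\in\Z}c_iX^i$, with $c_i\in\OO$, that converges for $0<v_p(X)\le1/(2p)$. It has at most $(p^2+p)(k+2)$ zeros on this annulus.

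Let $i_0$ be the first index with $|c_{i_0}|=1$, and let $i_1$ be an index that dominates at $v_p(X)=1/(2p)$. Then $i_0\ge-(p+1)$, and the Newton polygon gives $i_0-i_1\le(p^2+p)(k+2)$. Since $v_p(c_i)\ge(i_1-i)/(2p)$, the claim follows.

The derivation $\partial$, given in weight $j$ by $12\theta-jE_2$, preserves integral holomorphic forms. So it raises the pole order by at most $1$. Hence
$$
kE_2f^*\equiv12g^*-\partial f^*\pmod{p^m}
$$
has pole order at most $B+1$.

On the other hand, \cite[Proposition 1]{ck}, applied modulo $p^d$, gives
$$
kE_2\equiv-24k\sum_{j=0}^{d-1}p^jf_j\,E_{p-1}^{-e_j}\pmod{p^m}.
$$
Here $f_j$ is an integral form of level $1$ and weight $2+(p-1)e_j$, and
$$
e_j=\frac{p^d-p^{d-j-1}}{p-1}\quad(j\le d-2),\qquad e_{d-1}=\frac{p^d+p^{d-1}-2}{p-1}.
$$
The powers of $E_{p-1}$ do not affect the congruence, because $p^{d-j-1}$ divides $e_j$. The form $f_{d-1}$ is a unit multiple of $E_{p+1}^{p^{d-1}}$, and so it does not vanish at any supersingular point.

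Multiply this expansion by $f^*$. The terms with $j\le d-2$ have pole order at most $e_{d-2}+B$. Since $v_p(kp^{d-1})=m-1$, the last term has pole order at least $e_{d-1}-k-p^2$. The hypothesis $k+2\le p^{d-5}$ implies $d\ge6$ and $m\le2d$. Therefore
$$
k+p^2+B\le(p^2+p+1)p^{d-5}+p^2+p+4pd\le p^{d-2}<e_{d-1}-e_{d-2}.
$$
So $kE_2f^*$ has pole order greater than $e_{d-2}+B$, which is at least $B+1$. This is a contradiction.
\end{proof}

\subsection{Crystalline deformation rings}
Take $G=\operatorname{Res}_{F/\Q_p}\GL_n$ and $K=\GL_n(\OO_F)$, with $p\nmid2n$. Regular Hodge--Tate types correspond to weights $\mu$ as in \cite{ceggps}. Let $R$ be the universal lifting ring of $\bar r$.

By \cite{eg}, $\bar r$ has a potentially diagonalizable lift of regular weight. So the construction of \cite{ceggps} provides a compact module $M_\infty$ with commuting continuous actions of $R$ and $K$. We use the following three properties.
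\begin{enumerate}
\item The module $M_\infty$ is projective in the category of compact $\OO_L[[K]]$-modules \cite[\S2]{ceggps}. Hence $\Pi:=\operatorname{Hom}^{\rm cts}_{\OO_L}(M_\infty,L)\widehat\otimes_L\C_p$ is a space of $p$-adic automorphic forms.
\item Let $\eta$ be a character of $\OO_F^\times$ of finite order, and let $\Pi_{\mu,\eta}$ be the part of $\Pi$ that is isotypic for $V_\mu\otimes(\eta\circ\det)$. Then $R$ acts on $\Pi_{\mu,\eta}$ through its reduced, $p$-torsion free potentially crystalline quotient of weight $\mu$ and of the scalar inertial type attached to $\eta$ \cite[\S4]{ceggps}.
\item The ring $R$ acts faithfully on $M_\infty$. This is proved in \cite[\S6]{bip}, building on \cite{ep}.
\end{enumerate}

\begin{proof}[Proof of Corollary \ref{cris}]
The weights under consideration all have the same restriction $\omega$ to the centre. The group $G/Z$ is $\Q_p$-simple, so $\Lambda^+$ tends to infinity along any sequence of distinct such weights.

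If the corollary fails, there is such a sequence $\mu_i$, together with elements $t_i$ of the kernel of $R^\epsilon\to R^\epsilon_{\mu_i}$ that are nonzero in $A$. Since $R^\epsilon$ is compact and $A$ is finite, we may assume that $t_i$ converges to some $t\ne0$.

As $p\nmid n$, the twist $r'\mapsto r'\otimes(\epsilon/\det r')^{1/n}$ defines a section $R^\epsilon\to R$ of the natural surjection. We use it to let $R^\epsilon$ act on $\Pi$. Let $\eta$ have $p$-power order. A point of the quotient in (2) is the twist of a crystalline lifting of $\bar r$ by a character of $p$-power order. For $\mu=\mu_i$, its twist with determinant $\epsilon$ is crystalline of weight $\mu_i$. Hence $t_i$ kills $\Pi_{\mu_i,\eta}$.

Let $w\in\Pi$ be fixed by some $K_c$ and have central character $\omega\eta^n$. Apply Theorem \ref{main}(iii) to $\Pi\otimes(\eta^{-1}\circ\det)$. It shows that the distance from $w$ to $\Pi_{\mu_i,\eta}$ tends to zero. So $tw=\lim t_iw=0$.

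It remains to see that such vectors $w$ span a dense subspace of $\Pi$. Write $Z_K=Z_0\times Z_1$, with $Z_0$ finite of order prime to $p$ and $Z_1$ pro-$p$. If $\Pi_\lambda\ne0$, then $\bar r$ has a crystalline lift of weight $\lambda$ by (2). Comparing its determinant with $\epsilon$ gives $\lambda=\omega$ on $Z_0$. The $\Pi_\lambda$ span a dense subspace, because polynomial functions are dense in $\CC(K)$. So $Z_0$ acts on all of $\Pi$ by $\omega$.

Since $p\nmid n$, we have $K=Z_1\times\det^{-1}(Z_0)$, and the $\eta^n$ run over all characters of $Z_1$ of finite order. So the products of the characters $\omega\eta^n$ of $Z_1$ with locally constant functions on $\det^{-1}(Z_0)$ span a dense subspace of $\CC(K)$. Their projections to $\Pi$ are vectors $w$ as above.

Thus $t$ kills $\Pi$, and hence $M_\infty$. This contradicts (3).
\end{proof}

\end{document}
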